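\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\DeclareMathOperator{\iso}{Iso}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fl}{Fl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title[Completion of symmetries]{Completion of symmetries: almost homogeneous manifolds and stability of non-compact actions}
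\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete $n$-dimensional Riemannian manifold with $|\sec|\le 1$, and let $G$ be a closed group of isometries. We prove that if $\diam(M/G)$ is below a constant depending only on $n$, then $M$ carries a $G$-invariant locally homogeneous metric. The same holds under a lower Ricci bound when the universal cover is non-collapsed. For discrete $G$ this is the almost flat manifold theorem.

Both results follow from a stability theorem. Along a convergent sequence of uniformly cocompact actions, each group extends to a Lie group that acts on the same manifold and has the same orbit space as the limit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Gromov and Ruh, a closed manifold with bounded curvature and sufficiently small diameter is an infranilmanifold. On the universal cover, this says that the deck group lies in a transitive Lie group. We study what happens when the deck group is replaced by an arbitrary closed group of isometries.

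Consider complete connected $n$-manifolds $M_i$ with a common lower Ricci bound, and closed groups $G_i\le\iso(M_i)$. A subsequence converges in the equivariant Gromov--Hausdorff sense \cite{FY}, which we write as
\[ (M_i,G_i,p_i)\xrightarrow{eGH}(X,G,p). \]
The group $G$ is often larger than the groups $G_i$, and one would like to know whether its additional symmetries can be realized on the manifolds $M_i$. The following is known.
\begin{enumerate}
\item\label{k1} If $|\sec|\le1$, the groups $G_i$ are discrete, and $\diam(M_i/G_i)\to0$, then the quotients are infranil. This is due to Gromov and Ruh \cite{Gr,Ru} for free actions; see \cite{Gh,GMR,Di} for other proofs and for orbifolds. For free actions, Huang, Kong, Rong, and Xu \cite{HKRX} replaced the curvature bound by a lower Ricci bound and non-collapsing of the universal cover.
\item\label{k2} If $|\sec|\le1$ and the $G_i$ are discrete and act freely, then the collapsing directions of $M_i/G_i$ are orbits of local nilpotent isometry groups of a nearby metric. This is the theory of Fukaya \cite{Fu} and Cheeger, Fukaya, and Gromov \cite{CFG}.
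\item\label{k3} If the $M_i$ are closed and converge smoothly to a closed manifold, then the action of $G_i$ is conjugate to that of a subgroup of $G$. This follows from work of Grove, Karcher, and Ruh \cite{GK,GKR}. Harvey \cite{Ha} obtained a version for Alexandrov spaces.
\item\label{k4} In the non-collapsed case, $\dim G\ge\limsup_i\dim G_i$, by N\'u\~nez-Zimbr\'on, Santos-Rodr\'iguez, and Zamora \cite{NSZ}.
\item\label{k5} Zamora \cite{Z} proved that the Lie algebra of $G$ has an ideal of dimension at most $\limsup_i\dim G_i$ with nilpotent quotient. In the non-collapsed case this dimension is attained.
\end{enumerate}

Results \eqref{k1}--\eqref{k3} produce symmetries of the manifolds $M_i$, but require discrete groups or bounded orbits. Results \eqref{k4} and \eqref{k5} allow all closed groups, but describe only the limit. To our knowledge, the problem has remained open for general closed groups, even when $|\sec|\le1$ and the quotients shrink to a point. Our first result settles that case.

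\begin{mainthm}\label{thm:A}
For $n\in\mathbb N$ and $\nu>0$ there are $\eps(n),\eps(n,\nu)>0$ with the following property. Let $M$ be a complete connected Riemannian $n$-manifold with universal cover $\tilde M$, and let $G\le\iso(M)$ be closed. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item $|\sec|\le1$ and $\diam(M/G)\le\eps(n)$.
\item $\ric\ge-(n-1)$, $\vol B_1(\tilde p)\ge\nu$ for some $\tilde p\in\tilde M$, and $\diam(M/G)\le\eps(n,\nu)$.
\end{enumerate}
Then $M$ admits a $G$-invariant locally homogeneous Riemannian metric.

Moreover, let $\tilde G\le\iso(\tilde M)$ be the group of lifts of elements of $G$. Then the orbits of its identity component are the fibers of a bundle of $\tilde M$ over a simply connected nilpotent Lie group.
\end{mainthm}

\begin{Rem}
If $G$ is discrete, the fibers are points, and one recovers \eqref{k1} apart from the bound on the holonomy. In (a) nothing is assumed about the volume, the diameter, or the injectivity radius of $M$ or $\tilde M$. In (b) the volume bound is needed, as shown by Ricci-flat K3 surfaces of small diameter. Our constants come from compactness arguments and are not explicit.
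\end{Rem}

\subsection{Completions}
Theorem \ref{thm:A} is a special case of a stability theorem, for which we need the following notion. Identity components are marked with a subscript $0$.

\begin{Def}[Completion]\label{def:completion}
Let $G\le\iso(M)$ be closed, with Lie algebra $\g$. An \emph{$\eps$-completion} of $G$ is a Lie group $\hat G$, with Lie algebra $\hat\g$, that acts smoothly, effectively, and properly on $M$ and satisfies:
\begin{enumerate}[label=(\Roman*)]
\item\label{c1} $G$ is a closed subgroup of $\hat G$, acting in the given way, and $\hat G=G\hat G_0$.
\item\label{c2} $\g$ is an ideal of $\hat\g$, and $\hat\g/\g$ is nilpotent.
\item\label{c3} For every $x\in M$, the orbit $\hat Gx$ lies in the $\eps$-neighborhood of $Gx$.
\end{enumerate}
\end{Def}

\begin{mainthm}\label{thm:B}
Let $(M_i,g_i)$ be complete simply connected $n$-manifolds with $|\sec|\le1$, and let $G_i\le\iso(M_i)$ be closed. Assume that $M_i/G_i$ converges in the Gromov--Hausdorff sense to a compact space $Y$. Then for large $i$ there are $\eps_i$-completions $\hat G_i$ of $G_i$, with $\eps_i\to0$, such that $M_i/\hat G_i$ is homeomorphic to $Y$. Moreover, $\hat G_i$ preserves a Riemannian metric $g_i'$ with
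\begin{equation}\label{eq:close}
e^{-\eps_i}g_i\le g_i'\le e^{\eps_i}g_i .
\end{equation}
\end{mainthm}

\begin{mainthm}\label{thm:C}
Let $M_i$ be complete simply connected $n$-manifolds with $\ric\ge-(n-1)$ and $\vol B_1(p_i)\ge\nu>0$. Let $G_i\le\iso(M_i)$ be closed with $\diam(M_i/G_i)\le D$. Assume that
\[ (M_i,G_i,p_i)\xrightarrow{eGH}(X,G,p) \]
and that every tangent cone of $X$ is $\R^n$. Then for large $i$ there are $\eps_i$-completions $\hat G_i$ of $G_i$, with $\eps_i\to0$, such that $M_i/\hat G_i$ is homeomorphic to $X/G$. Moreover, $\dim\hat G_i=\dim G$, and in suitable bases the structure constants of $\hat\g_i$ converge to those of $\g$.
\end{mainthm}

Thus, in the setting of Theorem \ref{thm:C}, the structure that \eqref{k5} finds in the limit already acts on $M_i$. We do not treat singular limits or unbounded quotients. Both theorems are reduced by Ricci flow to the following one.

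\begin{Thm}\label{thm:smooth}
Let $(M_i,g_i)$ be complete simply connected $n$-manifolds such that, for each $k\ge0$, $|\nabla^k\Rm|$ is bounded independently of $i$. Let $G_i\le\iso(M_i)$ be closed with $\diam(M_i/G_i)\le D$. After passing to a subsequence, $M_i/G_i$ converges to a compact space $Y$ and the conclusions of Theorem \ref{thm:B} hold.

If also $\inf_i\inj(M_i)>0$ and $(M_i,G_i,p_i)\xrightarrow{eGH}(X,G,p)$, then the last sentence of Theorem \ref{thm:C} holds as well.
\end{Thm}

\subsection{Diameter gaps and stability of orbit spaces}
Non-transitive isometric actions on the unit sphere $S^n$, $n\geq 2$, have quotients of diameter bounded away from zero \cite{Gre}, even independently of $n$ \cite{GLLM}. In a fixed dimension, such a gap requires only a curvature bound and a finite fundamental group.

\begin{Cor}\label{cor:gap}
Let $M$ be a closed connected $n$-manifold with finite fundamental group, and let $G\le\iso(M)$ be closed and not transitive. If $|\sec|\le1$, then $\diam(M/G)>\eps(n)$. If $\ric\ge-(n-1)$ and $\vol B_1(\tilde p)\ge\nu$ for some $\tilde p\in\tilde M$, then $\diam(M/G)>\eps(n,\nu)$.
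\end{Cor}

Zamora \cite{Z} showed that if a non-collapsed limit group has a perfect Lie algebra, then $\dim G_i=\dim G$ and $(G_i)_0$ is topologically perfect for large $i$. In the setting of Theorem \ref{thm:C} we also control the orbit spaces.

\begin{Cor}\label{cor:perfect}
In Theorem \ref{thm:C}, assume $\g=[\g,\g]$. Then for large $i$ one has $\g_i=[\g_i,\g_i]$, and $M_i/G_i$ is homeomorphic to $X/G$.
\end{Cor}

\subsection{Strategy}
For compact groups, one embeds $G_i$ in $G$ and transports the action of $G$ to $M_i$. This cannot work in general, as observed in \cite{Z}.

\begin{Exa}
Let $M_i$ be the Heisenberg group with a left-invariant metric multiplied by $i$. Let $G_i$ be generated by the center and a lattice so fine that $\diam(M_i/G_i)\to0$. The limit is $\R^3$ acting on itself, and $G_i$ does not embed in it. The Heisenberg group is a completion of $G_i$. It has the dimension of the limit group, but not its bracket.
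\end{Exa}

So the bracket of the completion has to be found together with its action. This is done in Steps 1--3 below, while Step 4 follows the main idea of \cite{Z}. One works with norms in which the structure constants are uniformly bounded. The connected part of the group then gives an ideal, and the discrete quotient forces nilpotency. In \cite{Z} this is carried out for the limit group. We carry it out for each large $i$, which first requires an ambient Lie algebra on $M_i$.

\textbf{Step 1:} We map the frame bundle $P_i$ of $M_i$ onto the limit $Q$ of the quotients $P_i/G_i$, as in \cite{Fu}. Each fiber carries a $G_i$-invariant frame with bounded structure functions, and its quotient by $G_i$ is very small.

\textbf{Step 2:} We perturb the frame on each fiber until its structure functions are constant. For discrete groups, results of this kind are due to Ruh, Ghanaat, and Min-Oo \cite{Ru,Gh,GMR}. As in Kuranishi's method \cite{Ku}, we solve part of the equation and obtain the rest from the Bianchi identity. The analysis rests only on the maximum principle and Schauder estimates, so $G_i$ need not be discrete, compact, or unimodular.

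\textbf{Step 3:} We match the Lie structures of different fibers. In \cite{CFG} this is done with Malcev's rigidity theorem, which is unavailable here. We use a linearization of Step 2 instead. The symmetries of the resulting frame of $P_i$ form the group $\hat G_i$.

\textbf{Step 4:} We apply the argument by ideal and discrete quotient inside $\hat G_i$. Since $\hat G_i$ is a Lie group, the commutator argument of Zassenhaus \cite{Za} replaces the theorem of Breuillard, Green, and Tao used in \cite{Z}.

\subsection{Outline}
Section \ref{sec:prelim} collects background material. Section \ref{sec:lie} contains the Lie theory for Step 4. Section \ref{sec:linear} proves linear estimates, which are used for Step 2 in Section \ref{sec:straight}. Steps 1 and 3 occupy Sections \ref{sec:fibration} and \ref{sec:construction}. The theorems are proved in Section \ref{sec:main} and the corollaries in Section \ref{sec:cor}.

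\section{Preliminaries}\label{sec:prelim}

\subsection{Framed manifolds}
Let $V$ be a Euclidean space with orthonormal basis $e_a$ and dual basis $e^a$. We write $B_s$ for its open ball of radius $s$ about $0$.

A \emph{frame} on a possibly disconnected manifold $F$ is a $V$-valued $1$-form $\omega$ that is an isomorphism at each point and whose metric $|\omega|^2$ is complete. For $v\in V$, we also write $v$ for the vector field $\omega^{-1}(v)$, and $\Fl_v$ for its time-one flow. The \emph{structure function} is
\[ c:F\to\Lambda^2V^*\otimes V,\qquad c(v,w)=\omega([v,w])=-d\omega(v,w). \]
The frame is \emph{bounded by} $A=(A_0,A_1,\dots)$ if $|v_1\cdots v_kc|\le A_k$ for all $k$ and all unit vectors $v_j$.

For $y\in F$ put $\Phi_y(v)=\Fl_v(y)$. Then $(\Phi_y^*\omega)_v(w)=\theta(1)$, where $\theta'=w-c(v,\theta)$ along the curve $\Phi_y(tv)$ and $\theta(0)=0$. Hence there is $r>0$, depending only on $A_0$, such that $\Phi_y^*\omega$ is within $1/4$ of the identity on $B_{2r}$. By induction, its derivatives there are bounded in terms of $A$ and $\dim V$.

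We use the local diffeomorphisms $\Phi_y$ as charts; they need not be injective. By path lifting, $\Phi_y(B_s)$ contains the ball of radius $s/2$ about $y$ for $s\le 2r$. The derivatives of $\Fl_v$ in these charts are uniformly bounded when $v$ ranges over a bounded set. For a function $u$ with values in a Euclidean space, set
\[ \|u\|_k:=\sup_{y\in F}\|u\circ\Phi_y\|_{C^{k,1/2}(B_r)} . \]
Replacing $r$ by $r/2$ gives an equivalent norm. Therefore the interpolation inequalities and the interior Schauder estimates for elliptic systems \cite{DN} hold globally for these norms, with constants depending only on $A$, $\dim V$, and the bounds for the system.

\subsection{Frame bundles}
Let $M$ be complete and let $P$ be its orthonormal frame bundle, with the right action of $K:=\mathrm O(n)$. The soldering form and the Levi-Civita connection combine to a frame
\[ \kappa:TP\to\R^n\oplus\mathfrak{so}(n). \]
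It is equivariant for the standard orthogonal representation of $K$, and $P\to M$ is a Riemannian submersion. By the structure equations, bounds on all $|\nabla^k\Rm|$ give a sequence $A$ by which $\kappa$ is bounded. A closed group of isometries of $M$ acts freely and properly on $P$, preserves $\kappa$, and commutes with $K$.

\subsection{Ricci flow}
All flows below are complete and have bounded curvature on compact time intervals. By uniqueness \cite{CZ}, isometries of $g(0)$ are isometries of $g(t)$. By Shi's estimates \cite{Sh}, a curvature bound on $[t/2,t]$ bounds all derivatives of the curvature at time $t$.

\begin{Thm}\label{thm:shi}\cite{Sh}.
There are $T,C>0$, depending only on $n$, such that the flow of a complete metric $g$ with $|\sec|\le1$ exists on $[0,T]$ and satisfies $|\sec|\le C$ and $e^{-Ct}g\le g(t)\le e^{Ct}g$.
\end{Thm}

The next statement is Perelman's pseudolocality theorem \cite[\S10]{Pe}, in the complete setting of \cite{CTY}, combined with the isoperimetric inequality of \cite{CM}. Here $b_n$ is the volume of the Euclidean unit ball.

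\begin{Thm}\label{thm:pseudo}
There is $\beta=\beta(n)\in(0,1)$ with the following property. Let $(M,g)$ be complete with bounded curvature, and let $\rho>0$. Assume $\ric\ge-\beta\rho^{-2}$ and $\vol B_\rho(x)\ge(1-\beta)b_n\rho^n$ for all $x$. Then the flow exists up to time $T=\beta\rho^2$, and
\[ |\sec_{g(t)}|\le\frac1{4nt},\qquad \inj_{g(t)}\ge\beta\sqrt t\qquad(0<t\le T). \]
\end{Thm}

We need a distance estimate of a well-known type; compare \cite{HKRX}. Write $d_t$ for the distance of $g(t)$.

\begin{Lem}\label{lem:holder}
In Theorem \ref{thm:pseudo}, assume $\rho\le1$. There is $C=C(n)$ such that
\[ d_T\le CT^{1/4}d_0^{1/2}\ \text{ if } d_0\le\sqrt T,\qquad d_0\le CT^{1/6}d_T^{2/3}\ \text{ if } d_T\le\sqrt T. \]
\end{Lem}

\begin{proof}
Since $|\ric|\le1/(4t)$, the distances $d_s$ and $d_T$ differ by a factor of at most $(T/s)^{1/4}$. By \cite[Lemma 8.3]{Pe}, $d_0\le d_s+C\sqrt s$. Taking $s=T^{1/3}d_T^{4/3}$ gives the second inequality.

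For the first, let $s=d_0(x,y)^2$, and let $\sigma$ be a minimizing $g(0)$-geodesic from $x$ to $y$. Choose a maximal subset of $\sigma$ that is $2\sqrt s$-separated for $d_s$. The $g(s)$-balls of radius $\sqrt s$ about its points are disjoint and have $g(s)$-volume at least $s^{n/2}/C$. They lie in the $g(0)$-ball of radius $C\sqrt s$ about $x$.

The lower bound on scalar curvature is preserved, so volumes grow by at most a factor $C$ up to time $s$. By Bishop's inequality, our subset has at most $C$ points. As $\sigma$ is connected, $d_s(x,y)\le C\sqrt s$. Hence $d_T(x,y)\le CT^{1/4}s^{1/4}$.
\end{proof}

\section{Almost dense subgroups of Lie groups}\label{sec:lie}

This section treats Step 4. We call a subset of a Riemannian manifold \emph{$\delta$-dense} if every point is joined to it by a path of length at most $\delta$.

\begin{Pro}\label{pro:nil}
For $m\in\mathbb N$ and $\Lambda\ge1$ there is $\delta>0$ such that the following holds. Let $\hat G$ be an $m$-dimensional Lie group with a left-invariant metric for which
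\begin{equation}\label{eq:bracket}
|[x,y]|\le\Lambda|x||y|\qquad\text{for all }x,y\in\hat\g .
\end{equation}
Let $G\le\hat G$ be closed and $\delta$-dense. Then $\hat G=G\hat G_0$, the subalgebra $\g$ is an ideal of $\hat\g$, and $\hat\g/\g$ is nilpotent.
\end{Pro}

We begin with the discrete case.

\begin{Lem}\label{lem:zass}
Let $N$ be a connected Lie group with a left-invariant metric satisfying \eqref{eq:bracket}. If $N$ has a discrete $\delta$-dense subgroup $\Gamma$ with $\delta\le1/(128\Lambda)$, then $N$ is nilpotent.
\end{Lem}

\begin{proof}
We use induction on $\dim N$, and assume $\dim N>0$. In the left trivialization, $d_x\exp=(1-e^{-\ad x})/\ad x$. So on the ball $|x|<1/(2\Lambda)$ of the Lie algebra $\mathfrak n$, the exponential map is a local diffeomorphism that changes lengths by a factor of at most $2$. The set
\[ \Sigma:=\{x\in\mathfrak n : |x|<1/(2\Lambda),\ \exp x\in\Gamma\} \]
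is closed and discrete in that ball. Put $s=1/(32\Lambda)$. By path lifting, each point of norm at most $s$ is within $2\delta<s$ of $\Sigma$. Hence the elements of $\Sigma$ of norm at most $2s$ span $\mathfrak n$.

Let $x$ be a shortest non-zero element of $\Sigma$. Take $y\in\Sigma$ with $|y|\le2s$, and set $x'=e^{\ad y}x$. Then $|x'-x|\le|x|/15$. The element $\exp(-x)\exp(x')$ lies in $\Gamma$ and is within $2|x|/15$ of the identity. It is therefore the exponential of an element of $\Sigma$ shorter than $x$, so it is trivial.

It follows that $e^{\ad x'}=e^{\ad x}$. Both exponents have norm less than $\log2$, so $\ad x'=\ad x$. Thus $x'-x$ is central and $\exp(x'-x)=e$. Since $x'-x\in\Sigma$ is shorter than $x$, it vanishes. The operator $(e^{\ad y}-1)/\ad y$ is invertible, so $[y,x]=0$. Such $y$ span $\mathfrak n$, and hence $x$ is central.

Let $Z=\exp(\R x)$. Both $Z$ and $\Gamma Z$ are products of a subset of $\Gamma$ with the compact set $\exp([0,1]x)$, so they are closed. The image of $\Gamma$ in $N/Z$ is closed and countable, hence discrete. It is $\delta$-dense for the quotient metric, which again satisfies \eqref{eq:bracket}. By induction $N/Z$ is nilpotent, and so is $N$.
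\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:nil}]
The quotient $G\backslash\hat G$ is compact and connected, which gives $\hat G=G\hat G_0$.

For $y\in\hat G$, let $\Pi(y)$ be the orthogonal projection of $\hat\g$ onto $\Ad(y^{-1})\g$. This function is invariant under left translation by $G$. Its derivative along a left-invariant field $v$ is
\begin{equation}\label{eq:pi}
v\Pi=-(I-\Pi)(\ad v)\Pi-\Pi(\ad v)^t(I-\Pi).
\end{equation}
Let $S$ be the supremum of $|v\Pi|$ over $\hat G$ and over unit vectors $v$. Differentiating \eqref{eq:pi} gives $|wv\Pi|\le CS$ for unit $v,w$, with $C=C(m,\Lambda)$. Each entry of $v\Pi$ vanishes on the $G$-orbit where the corresponding entry of $\Pi$ is maximal. That orbit is $2\delta$-dense, so $S\le C\delta S$ with a new $C$. For small $\delta$ we get $S=0$, and $\g$ is an ideal.

The group $N=\hat G_0/G_0$ with the quotient metric satisfies \eqref{eq:bracket}. Its subgroup $(G\cap\hat G_0)/G_0$ is discrete and $\delta$-dense. Lemma \ref{lem:zass} finishes the proof.
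\end{proof}

\section{Linear estimates on small quotients}\label{sec:linear}

\begin{Def}[Small triple]
Let $\omega$ be a frame on $F$ bounded by $A$, and let a Lie group $G$ act freely and properly on $F$, preserving $\omega$. We call $(F,\omega,G)$ \emph{$\delta$-small} if $F/G$ is connected and has diameter at most $\delta$ in the quotient metric.
\end{Def}

In this section and the next, $(F,\omega,G)$ is $\delta$-small. The letter $C$ denotes constants depending only on $A$ and $\dim V$. The letter $\eta$ denotes positive quantities that depend only on $\delta$, $A$, and $\dim V$, and tend to $0$ with $\delta$. Both may change from line to line, and $\delta$ is always assumed small enough.

Let $\Cs^k$ be the Banach space of $G$-invariant functions with $\|u\|_k<\infty$; the target will be clear from the context. These are the $C^{k,1/2}$ functions on the closed manifold $F/G$. We write $\bar u$ for the mean of $u$ with respect to the Riemannian volume of $F/G$, and $\Cs^k_0$ for the subspace where $\bar u=0$.

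The basic observation is that lower order terms are negligible.

\begin{Lem}\label{lem:small}
For $k\in\{0,1\}$ and $u\in\Cs^{k+1}_0$, one has $\|u\|_k\le\eta\|u\|_{k+1}$. For $u\in\Cs^1$ and $v\in V$, one has $\sup|vu|\le\eta|v|\|u\|_1$.
\end{Lem}

\begin{proof}
If $\bar u=0$, then $\sup|u|\le C\delta\|u\|_1$. The first claim follows from the interpolation inequality $\|u\|_k\le s\|u\|_{k+1}+C(s)\sup|u|$, valid for every $s>0$.

Each component of $vu$ is invariant and vanishes where the corresponding component of $u$ is maximal. So $\sup|vu|\le C\delta^{1/2}|v|\|u\|_1$.
\end{proof}

Using $\omega$, we identify $V$-valued $p$-forms with functions $F\to\Lambda^pV^*\otimes V$. A form is \emph{constant} if this function is constant. Letting the vector fields $e_a$ act on the coefficients, define
\[ \D:=\sum_a e^a\wedge e_a,\qquad \D^*:=-\sum_a\iota_{e_a}e_a,\qquad L:=-\sum_a e_ae_a . \]
These operators preserve $G$-invariance and annihilate constant forms. We use the following facts.
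\begin{itemize}
\item $d-\D$ has order zero.
\item $(\D^*)^2$ and $\D\D^*+\D^*\D-L$ have order one.
\item $\D^*\D=L$ on functions.
\end{itemize}
The operators in the first two items have coefficients linear in $c$. For the second item, note that the second order terms occur only through the commutators $[e_a,e_b]$.

\begin{Lem}\label{lem:laplace}
The map $(u,\lambda)\mapsto Lu+\lambda$, with $u\in\Cs^2_0$ and $\lambda$ constant, is an isomorphism onto $\Cs^0$. Moreover,
\[ \|u\|_2+|\lambda|\le C\|Lu+\lambda\|_0 . \]
\end{Lem}

\begin{proof}
We may assume that $u$ is real-valued. Since $Lu\ge0$ at a maximum of $u$ and $Lu\le0$ at a minimum, $|\lambda|\le\sup|Lu+\lambda|$. The Schauder estimate and Lemma \ref{lem:small} give
\[ \|u\|_2\le C(\|Lu\|_0+\sup|u|)\le C\|Lu+\lambda\|_0+\eta\|u\|_2, \]
which proves the inequality. The operator $L$ descends to a scalar elliptic operator of second order on the closed manifold $F/G$, so it has index zero. Our map then also has index zero, and it is injective.
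\end{proof}

\begin{Lem}\label{lem:dirac}
Let $\sigma\in\Cs^1_0$ be a $V$-valued $p$-form, and let $\lambda,\lambda'$ be constant forms. Then
\[ \|\sigma\|_1+|\lambda|+|\lambda'|\le C\big(\|\D\sigma-\lambda\|_0+\|\D^*\sigma-\lambda'\|_0\big). \]
\end{Lem}

\begin{proof}
The first order system $\D+\D^*$ is uniformly elliptic, so
\[ \|\sigma\|_1\le C\big(\|\D\sigma\|_0+\|\D^*\sigma\|_0+\sup|\sigma|\big). \]
By Lemma \ref{lem:small}, $\sup|\sigma|\le\eta\|\sigma\|_1$ and $|\lambda|\le\|\D\sigma-\lambda\|_0+\eta\|\sigma\|_1$. The same holds for $\lambda'$ with $\D^*$. Combine these inequalities and absorb the terms $\eta\|\sigma\|_1$.
\end{proof}

\section{Straightening a frame}\label{sec:straight}

We now carry out Step 2. For $\mu\in\Lambda^2V^*\otimes V$ and a $V$-valued $1$-form $\omega'$, we write $\mu(\omega',\omega')$ for the $2$-form $(X_1,X_2)\mapsto\mu(\omega'X_1,\omega'X_2)$.

\begin{Pro}\label{pro:straight}
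There are a smooth $G$-invariant frame $\omega'=\omega+u$ and a Lie bracket $\mu$ on $V$ such that
\begin{equation}\label{eq:MC}
d\omega'+\mu(\omega',\omega')=0,\qquad \|u\|_2+\sup|\mu-c|\le\eta .
\end{equation}
They can be chosen with the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{natural} The assignment $\omega\mapsto(\omega',\mu)$ commutes with equivariant diffeomorphisms and with linear isometries of $V$.
\item\label{family} Let $\omega_s$ be a smooth family of frames on $F$, all bounded by $A$, with $(F,\omega_s,G)$ $\delta$-small. Then $(\omega'_s,\mu_s)$ is a smooth family, and $\|\partial_s\omega'_s\|_2\le C\|\partial_s\omega_s\|_2$.
\end{enumerate}
\end{Pro}

\begin{proof}
For a $1$-form $u\in\Cs^2_0$ and any $\mu\in\Lambda^2V^*\otimes V$, put $\omega'=\omega+u$ and $\Omega=d\omega'+\mu(\omega',\omega')$. Explicitly,
\[ \Omega(v,w)=-c(v,w)+\D u(v,w)-u(c(v,w))+\mu(v+uv,\,w+uw). \]
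We first solve an elliptic part of the equation $\Omega=0$, and then show that this suffices.

\emph{The elliptic problem.} With a constant $1$-form $\lambda$ as a further unknown, define
\[ \Psi(u,\mu,\lambda):=\big(\D^*\Omega+\D\D^*u+\lambda,\ \bar\Omega\big)\in\Cs^0\times(\Lambda^2V^*\otimes V). \]
This is a polynomial map, and its second derivative is bounded by $C$ on the unit ball about $z_0=(0,\bar c,0)$. At $z_0$ we have $\Omega=\bar c-c$, so $\|\Psi(z_0)\|\le\eta$ by Lemma \ref{lem:small}.

Since $\D^*$ annihilates constants, the differential of $\Psi$ at $z_0$ is
\[ (\dot u,\dot\mu,\dot\lambda)\mapsto(L\dot u+\dot\lambda,\ \dot\mu) \]
plus terms of norm at most $C\|\dot u\|_1\le\eta\|\dot u\|_2$. By Lemma \ref{lem:laplace}, it is invertible with inverse bounded by $C$. The same is then true on a ball about $z_0$ whose radius does not depend on $\delta$.

By the contraction principle, $\Psi$ has exactly one zero $(u,\mu,\lambda)$ in such a ball, and this zero is within $\eta$ of $z_0$. This gives the inequality in \eqref{eq:MC}, so $\omega'$ is a frame. The equation for $u$ is semilinear with principal part $L$, so $u$ is smooth.

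\emph{Vanishing of $\Omega$.} Put $\varphi=\D^*u$. We have
\[ \D^*\Omega+\D\varphi+\lambda=0,\qquad\bar\Omega=0 . \]
Applying $\D^*$ gives $L\varphi=-(\D^*)^2\Omega$, and the operator on the right has order one. By Lemma \ref{lem:laplace}, $\|\varphi-\bar\varphi\|_2\le C\|\Omega\|_1$. Lemma \ref{lem:small} then yields
\begin{equation}\label{eq:div}
\|\D^*\Omega+\lambda\|_0=\|\D\varphi\|_0\le C\|\varphi-\bar\varphi\|_1\le\eta\|\Omega\|_1 .
\end{equation}
Let $J(x,y,z)=\sum_{\rm cyc}\mu(\mu(x,y),z)$, a constant $3$-form. Differentiating the definition of $\Omega$ gives the Bianchi identity
\[ d\Omega(X_1,X_2,X_3)=\sum_{\rm cyc}\mu\big(\Omega(X_1,X_2),\omega'X_3\big)-J(\omega'X_1,\omega'X_2,\omega'X_3). \]
Consequently
\begin{equation}\label{eq:curl}
\|\D\Omega+J\|_0\le C\|\Omega\|_0+C|J|\,\|u\|_0\le\eta\big(\|\Omega\|_1+|J|\big).
\end{equation}
From \eqref{eq:div}, \eqref{eq:curl}, and Lemma \ref{lem:dirac} we get
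\[ \|\Omega\|_1+|J|\le\eta\big(\|\Omega\|_1+|J|\big). \]
Thus $\Omega=0$ and $J=0$, which proves \eqref{eq:MC} and the Jacobi identity.

\emph{Dependence on $\omega$.} The map $\Psi$ and the norms are natural, so \ref{natural} follows from uniqueness.

For \ref{family}, work near $s=0$. Identify the spaces $\Cs^2_0$ of the frames $\omega_s$ with that of $\omega_0$ by subtracting means. Then $\Psi_s$ is a smooth family of maps between fixed Banach spaces. Its coefficients involve at most two derivatives of $\omega_s$. The logarithmic $s$-derivative of the volume density of $F/G$ is bounded by $C\sup|\partial_s\omega_s|$. Hence $\|\partial_s\Psi_s\|\le C\|\partial_s\omega_s\|_2$ at the solution.

The implicit function theorem gives a smooth family of zeros satisfying the stated bound. By uniqueness these are the zeros chosen above. Elliptic regularity shows that they are jointly smooth in $s$ and the point of $F$.
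\end{proof}

The frame $\omega'$ has constant structure function $\mu$, and $(F,\omega',G)$ is $2\delta$-small. In the next lemma, all norms, means, and identifications refer to $\omega'$. The norms $\|\cdot\|_1$ of $\omega$ and $\omega'$ are uniformly equivalent.

By \eqref{eq:MC} and the Jacobi identity, $d_\mu\xi(v):=v\xi+\mu(v,\xi)$ is a flat connection on $V$-valued functions. Its exterior derivative $d_\mu$ satisfies $d_\mu^2=0$, and it differs from $\D$ by an operator of order zero with constant coefficients. Cartan's formula shows that, for a vector field $X$,
\begin{equation}\label{eq:lie}
\mathcal L_X\omega'=d_\mu(\omega'X).
\end{equation}

\begin{Lem}\label{lem:linearized}
Let $\tau$ be a smooth invariant $V$-valued $1$-form such that $d_\mu\tau$ is constant. There is a unique smooth invariant function $\xi:F\to V$ with $\bar\xi=0$ such that $\tau-d_\mu\xi$ is constant. It satisfies $\sup|\xi|\le\eta\|\tau\|_1$ and depends smoothly on parameters.
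\end{Lem}

\begin{proof}
The operator $\D^*d_\mu-L$ on functions has order one. By Lemmas \ref{lem:small} and \ref{lem:laplace}, there are unique $\xi\in\Cs^2_0$ and constant $\lambda$ with
\[ \D^*d_\mu\xi+\lambda=\D^*\tau, \]
and $\|\xi\|_2\le C\|\tau\|_1$. Any $\xi$ as in the statement solves this equation with $\lambda=0$. This gives uniqueness and the bound on $\sup|\xi|$. Smoothness, also in parameters, follows from ellipticity.

Let $\sigma$ be $\tau-d_\mu\xi$ minus its mean. Both $\D^*\sigma$ and $d_\mu\sigma$ are constant. Lemma \ref{lem:dirac} gives $\|\sigma\|_1\le C\|\sigma\|_0\le\eta\|\sigma\|_1$, so $\sigma=0$.
\end{proof}

\section{The limit of the frame bundles}\label{sec:fibration}

In Sections \ref{sec:fibration} and \ref{sec:construction} we assume the hypotheses of the first paragraph of Theorem \ref{thm:smooth}. We pass to a subsequence along which $M_i/G_i$ converges to a compact space $Y$.

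Let $(P_i,\kappa_i)$ be the frame bundles, and let $V=\R^n\oplus\mathfrak{so}(n)$. The closed manifold $Q_i:=P_i/G_i$ has at most two components. We give it the quotient distance $d_i$, truncated at $1$. A sequence of $G_i$-invariant maps from $P_i$ to a Euclidean space is \emph{tame} if its derivatives of each order $k\ge0$ are bounded independently of $i$.

The following is a version of Fukaya's fibration theorem \cite{Fu}. We include a proof because the groups are not discrete.

\begin{Pro}\label{pro:fibration}
After passing to a subsequence, there are:
\begin{itemize}
\item a closed manifold $Q$ with a smooth $K$-action and a compatible distance $d$;
\item a surjective $K$-equivariant bundle map $a:Q\times V\to TQ$;
\item smooth $G_i$-invariant, $K$-equivariant maps $f_i:P_i\to Q$.
\end{itemize}
The quotient $Q/K$ is homeomorphic to $Y$, the sequence $f_i$ is tame for an embedding of $Q$ in a Euclidean space, and
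\begin{gather}
\sup_{y\in P_i}\big|d_yf_i\circ\kappa_i^{-1}-a_{f_i(y)}\big|\to0,\label{eq:df}\\
\sup_{y,y'\in P_i}\big|d_i(G_iy,G_iy')-d(f_i(y),f_i(y'))\big|\to0.\label{eq:gh}
\end{gather}
\end{Pro}

\begin{proof}
Fix a non-principal ultrafilter, and let $(Q,d)$ be the ultralimit of the spaces $(Q_i,d_i)$. We write $[y_i]\in Q$ for the point defined by a sequence $y_i\in P_i$. The curvature and diameter bounds make the $Q_i$ uniformly totally bounded, so $Q$ is compact. The actions of $K$ and the flows $\Fl_v$ are uniformly Lipschitz and commute with $G_i$, so they pass to $Q$. Clearly $Q/K$ is homeomorphic to $Y$.

\emph{Functions on $Q$.} Let $\mathcal O$ be the set of functions on $Q$ that are ultralimits of real-valued tame sequences. It is closed under applying smooth functions of several variables, and under precomposition with $\Fl_v$ and with elements of $K$. If $\phi$ is the limit of a tame sequence $\phi_i$, then by Taylor's formula the limit of $v\phi_i$ is
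\[ v\phi:=\tfrac{d}{dt}\big|_{t=0}\,\phi\circ\Fl_{tv}\in\mathcal O . \]

The set $\mathcal O$ separates points. Indeed, let $\psi_i$ be the $d_i$-distance to a point of $Q_i$, and let $\chi$ be a smooth probability density supported in $B_s$, with $s$ small. Then
\[ \phi_i(y):=\int\psi_i(\Phi_y(v))\chi(v)\,dv \]
is invariant and within $s$ of $\psi_i$. In a chart, a change of variables writes $\phi_i$ as the integral of $\psi_i$ against a kernel with uniformly bounded derivatives. So $\phi_i$ is tame.

\emph{The smooth structure.} For $q\in Q$ put
\[ E_q:=\{v\in V : v\phi(q)=0\text{ for all }\phi\in\mathcal O\},\qquad\Phi_q(v):=\Fl_v(q). \]
The map $\Phi_q$ sends neighborhoods of $0$ to neighborhoods of $q$, because this holds uniformly in $P_i$. If $q=[y_i]$, the ultralimit of the differentials of $\Fl_v$ at $y_i$ is an automorphism of $V$ that carries $E_q$ onto $E_{\Fl_v(q)}$. Hence $\dim E_q$ is locally constant. It is also $K$-invariant, and $Y$ is connected, so it equals a constant $m$.

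For $\phi\in\mathcal O$, the function $\phi\circ\Phi_q$ is smooth on $B_r$. At each point of $B_r$, the common kernel of the differentials of these functions has dimension $m$. Choose $h=(h_1,\dots,h_\ell)$ in $\mathcal O$, with $\ell=\dim V-m$, such that $h\circ\Phi_q$ is a submersion with connected fibers on a neighborhood $W$ of $0$.

On $W$, every $\phi\circ\Phi_q$ is then a smooth function of $h\circ\Phi_q$. Since $\mathcal O$ separates points, $h$ is injective on $\Phi_q(W)$. For a compact neighborhood $W'\subset W$ of $0$, it therefore maps the neighborhood $\Phi_q(W')$ of $q$ homeomorphically onto a neighborhood of $h(q)$. These maps form a smooth atlas in which all elements of $\mathcal O$ are smooth.

By compactness, finitely many elements of $\mathcal O$ embed $Q$ in a Euclidean space. Hence $\mathcal O=C^\infty(Q)$. Each $v\in V$ acts on $\mathcal O$ as a derivation, that is, as a vector field $a(v)$. The map $a_q$ has kernel $E_q$, so it is onto. Elements of $K$ act by diffeomorphisms, and $\mathrm{SO}(n)$ acts through the flows of $a(\mathfrak{so}(n))$. So the action is smooth, and $a$ is equivariant.

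\emph{The maps $f_i$.} Choose an equivariant embedding $j$ of $Q$ in an orthogonal representation of $K$ (Mostow--Palais, see \cite[Chapter VI]{Br}). It is the limit of a tame sequence $j_i$, which we make equivariant by averaging over $K$. For almost all $i$ with respect to the ultrafilter, $j_i$ takes values in a fixed small tubular neighborhood of $j(Q)$. Let $f_i$ be $j_i$ followed by the nearest point projection.

For every sequence $y_i$, the ultralimit of $f_i(y_i)$ is $[y_i]$, and that of $d_{y_i}f_i(v)$ is $a_{[y_i]}(v)$. So \eqref{eq:df} and \eqref{eq:gh} hold along the ultrafilter, and hence along a subsequence.
\end{proof}

The spaces $E_q=\ker a_q$ form a $K$-invariant subbundle $E\subset Q\times V$. By \eqref{eq:df}, $f_i$ is a submersion for large $i$. Its image is open, closed, and $K$-invariant, so it is onto. On the fiber $F_{i,q}:=f_i^{-1}(q)$ define
\[ \omega_{i,q}:=\operatorname{pr}_{E_q}\circ\,\kappa_i:TF_{i,q}\to E_q, \]
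where $\operatorname{pr}_{E_q}$ is the orthogonal projection.

\begin{Lem}\label{lem:fibers}
There are $A$ and $\delta_i\to0$ such that, for large $i$ and all $q\in Q$, the form $\omega_{i,q}$ is a frame bounded by $A$ and the triple $(F_{i,q},\omega_{i,q},G_i)$ is $\delta_i$-small.
\end{Lem}

\begin{proof}
By \eqref{eq:df}, the spaces $\kappa_i(\ker d_yf_i)$ are uniformly close to $E_{f_i(y)}$. So $\omega_{i,q}$ is a frame. The $\kappa_i$-components of its vector fields are smooth functions of $f_i$ and $df_i\circ\kappa_i^{-1}$. Tameness therefore gives $A$.

Let $y,y'\in F_{i,q}$. By \eqref{eq:gh}, after moving $y'$ by an element of $G_i$ we have $y'=\Phi_y(v)$, where $|v|$ tends to $0$ uniformly in $y,y',q$. The maps $f_i\circ\Phi_y$ are submersions with uniform bounds. By the implicit function theorem, $0$ and $v$ are joined in their level set by a path whose length is at most a fixed multiple of $|v|$.
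\end{proof}

\section{Construction of the completion}\label{sec:construction}

We fix a large $i$ and drop it from the notation. Constants do not depend on $i$, and $o(1)$ denotes quantities that tend to $0$ uniformly as $i\to\infty$.

Apply Proposition \ref{pro:straight} to each fiber $F_q$. We obtain frames $\omega'_q:TF_q\to E_q$ and Lie brackets $\mu_q$ on $E_q$. They are $K$-equivariant by \ref{natural}. The map $P/G\to Q$ is a proper submersion, so $f$ is $G$-equivariantly locally trivial. By \ref{family}, the pair $(\omega'_q,\mu_q)$ depends smoothly on $q$.

For a section $v$ of $E$, let $v'$ be the vertical vector field on $P$ that equals $(\omega'_q)^{-1}(v(q))$ on $F_q$. Let $\mathcal V$ be the space of these fields. By \eqref{eq:MC}, $[v',w']=\mu(v,w)'$.

Let $\mathcal N$ be the space of $G$-invariant vector fields $U$ on $P$ that project to $Q$ and satisfy $[U,\mathcal V]\subset\mathcal V$. It is a Lie algebra containing $\mathcal V$. It is also a $C^\infty(Q)$-module, since functions on $Q$ are constant along the fibers. By equivariance, it contains the fundamental vector fields of the $K$-action.

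\begin{Lem}\label{lem:kappa}
There is a $G$-invariant, $K$-equivariant frame $\kappa':TP\to V$ with $\kappa'=(I+o(1))\kappa$ that has the following properties. Write $v^\sharp:=(\kappa')^{-1}(v)$ for $v\in V$.
\begin{enumerate}[label=(\roman*)]
\item The field $v^\sharp$ projects to $a(v)$.
\item The fields $e_a^\sharp$ form a basis of the $C^\infty(Q)$-module $\mathcal N$.
\item The restriction of $\kappa'$ to $TF_q$ is $\omega'_q$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $z$ be a vector field on $Q$, and let $Z$ be its lift orthogonal to the fibers. The flow of $Z$ commutes with $G$ and permutes the fibers. In a local orthonormal trivialization of $E$, we can therefore define $\tau:=\mathcal L_Z\omega'$ on each fiber. On $F_q$ it depends linearly on $z(q)$, and a change of trivialization adds a form that is constant for $\omega'_q$.

Differentiating \eqref{eq:MC} along $Z$ shows that $d_\mu\tau$ is constant on $F_q$. We use finitely many fixed trivializations. By tameness, $\|\mathcal L_Z\omega\|_2\le C|z(q)|$ on $F_q$. Proposition \ref{pro:straight}\ref{family} then gives $\|\tau\|_1\le C|z(q)|$.

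Let $\xi$ be given on each fiber by Lemma \ref{lem:linearized}. It does not depend on the trivialization, it is smooth on $P$, and $|\xi|\le o(1)|z|$. Set
\[ \hat z:=Z-(\omega')^{-1}(\xi). \]
By \eqref{eq:lie}, $\mathcal L_{\hat z}\omega'=\tau-d_\mu\xi$ is constant on each fiber. This says precisely that $[\hat z,\mathcal V]\subset\mathcal V$, so $\hat z\in\mathcal N$. The map $z\mapsto\hat z$ is $C^\infty(Q)$-linear and $K$-equivariant.

For $v\in V$ define
\[ v^\sharp:=(\operatorname{pr}_Ev)'+\widehat{a(v)}\in\mathcal N . \]
By \eqref{eq:df} and \eqref{eq:MC}, the images of the two summands under $\kappa$ are within $o(1)|v|$ of $\operatorname{pr}_Ev$ and $v-\operatorname{pr}_Ev$, respectively. So the fields $v^\sharp$ define a frame $\kappa'=(I+o(1))\kappa$. Invariance, equivariance, (i), and (iii) are immediate.

For (ii), take $U\in\mathcal N$. Since $a$ is surjective, we can subtract a $C^\infty(Q)$-combination of the $e_a^\sharp$ and assume that $U$ is vertical. By \eqref{eq:lie}, $d_\mu(\omega'U)$ is then constant on each fiber. The uniqueness in Lemma \ref{lem:linearized}, with $\tau=0$, shows that $\omega'U$ equals its mean on each fiber. Hence $U\in\mathcal V$, and by (iii) it is a combination of the $e_a^\sharp$.
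\end{proof}

Define $\hat G$ to be the group of diffeomorphisms of $P$ that preserve $\kappa'$ and $f$ and commute with $K$. It contains $G$.

\begin{Lem}\label{lem:transitive}
$\hat G$ is a Lie group that acts freely and properly on $P$, and its orbits are the fibers of $f$.
\end{Lem}

\begin{proof}
A diffeomorphism that preserves a frame and fixes a point is the identity on the component of that point. Since $K$ permutes the components of $P$ transitively, $\hat G$ acts freely. It is closed in the isometry group of $|\kappa'|^2$, so it is a Lie group acting properly \cite{Ko}.

To prove transitivity on the fibers we use Cartan's graph method. By Lemma \ref{lem:kappa}(i), the fields $(v^\sharp,v^\sharp)$ are tangent to the manifold
\[ P\times_QP=\{(y,y') : f(y)=f(y')\}. \]
By Lemma \ref{lem:kappa}(ii), the structure function of $\kappa'$ is a function on $Q$. So these fields span an integrable distribution. Again by (ii), this distribution contains the fundamental fields of the diagonal $K$-action. Thus each leaf is invariant under $K_0=\mathrm{SO}(n)$.

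Let $S$ be the leaf through $(y,y')$, and let $P^0$ be the component of $y$. The first projection $S\to P^0$ is a local diffeomorphism. It has the path lifting property because $\kappa'$ is complete, so it is a covering. As $M$ is simply connected, it is orientable, and $P^0/K_0=M$. The induced covering $S/K_0\to M$ is connected, hence trivial. So $S\to P^0$ is a diffeomorphism. The same argument applies to the second projection.

Therefore $S$ is the graph of a $K_0$-equivariant diffeomorphism between components of $P$ that preserves $\kappa'$ and $f$ and sends $y$ to $y'$. Its $K$-equivariant extension to $P$ lies in $\hat G$.
\end{proof}

Since $\hat G$ commutes with the compact group $K$, it acts smoothly and properly on $M=P/K$. It preserves the quotient metric $g'$ of $|\kappa'|^2$.

\begin{Lem}\label{lem:effective}
The action of $\hat G$ on $M$ is effective.
\end{Lem}

\begin{proof}
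Since $\kappa'=(I+o(1))\kappa$, we have $\gamma^*\kappa=(I+o(1))\kappa$ uniformly over all $\gamma\in\hat G$. Suppose that $\gamma$ acts trivially on $M$, and write $\gamma(y)=yk$ for a given $y$. Then $\gamma^j(y)=yk^j$ for all $j\in\mathbb Z$, and at $y$ the map $\gamma^j$ multiplies the soldering form by $k^{-j}$. So all powers of $k$ are within $o(1)$ of the identity. Hence $k=I$, and $\gamma$ is trivial by freeness.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $\hat G_i$ and $g_i'$ be as in Section \ref{sec:construction}. The estimate $\kappa_i'=(I+o(1))\kappa_i$ gives \eqref{eq:close}. By Lemma \ref{lem:transitive},
\[ M_i/\hat G_i\cong Q/K\cong Y. \]
Property \ref{c3} follows from Lemma \ref{lem:fibers}.

An orbit map identifies $\hat G_i$ with a fiber $F_{i,q}$, and $\omega'_{i,q}$ with a left-invariant frame. Thus $\hat\g_i\cong(E_q,\mu_{i,q})$. These brackets are uniformly bounded, and $G_i$ is closed and $2\delta_i$-dense in $\hat G_i$. Proposition \ref{pro:nil} gives \ref{c1} and \ref{c2}.

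Now assume the additional hypotheses. By Cheeger--Gromov compactness, we may assume that $X$ is a smooth manifold and that the convergence is smooth. Then $(P_i,\kappa_i)$ converges smoothly to the frame bundle $(P_X,\kappa)$ of $X$. Isometries in $G_i$ with bounded displacement at $p_i$ subconverge smoothly to elements of $G$, and every element of $G$ arises in this way. So distances between $G_i$-orbits in $P_i$ converge to distances between $G$-orbits in $P_X$.

By tameness, a subsequence of $f_i$ converges smoothly to a map $f_\infty:P_X\to Q$. By \eqref{eq:df}, it is a submersion with $df_\infty\circ\kappa^{-1}=a$. By \eqref{eq:gh}, its fibers are the $G$-orbits. Hence
\[ \dim G=\operatorname{rank}E=\dim\hat G_i . \]

Take frames $y_i\to y\in P_X$ and put $q_i=f_i(y_i)$. The pointed framed fibers $(F_{i,q_i},\omega_{i,q_i},y_i)$ converge smoothly to the orbit $Gy$ with the restriction of $\kappa$. This restriction is a left-invariant frame on $G$. So the structure functions of $\omega_{i,q_i}$ at $y_i$ converge to the bracket of $\g$. By \eqref{eq:MC}, so do the brackets $\mu_{i,q_i}$.
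\end{proof}

For Theorems \ref{thm:B} and \ref{thm:C}, it suffices to fix $\eps>0$ and show that every subsequence has a further subsequence along which the conclusions hold with error $\eps$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Run the flow of Theorem \ref{thm:shi} for a fixed time $t$ with $Ct<\eps/2$. The metrics $g_i(t)$ are $G_i$-invariant and satisfy the hypotheses of Theorem \ref{thm:smooth}. They are uniformly bi-Lipschitz to $g_i$, so any limit of their quotients is homeomorphic to $Y$. Theorem \ref{thm:smooth} now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We use the volume convergence theorem \cite{Co,CC}. Since all tangent cones of $X$ are Euclidean, each $x\in X$ has a small radius at which the ball about $x$ has more than $1-\beta/2$ times the volume of the hyperbolic ball. This persists for nearby centers and, by the Bishop--Gromov inequality, for smaller radii. As $X/G$ is compact, one radius $\rho\le1$ with $(n-1)\rho^2\le\beta$ works for all $x$.

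Every $G_i$-orbit meets the closed ball of radius $D$ about $p_i$. So volume convergence gives $\vol B_\rho(x)\ge(1-\beta)b_n\rho^n$ for all $x\in M_i$ and large $i$. Each $M_i$ has bounded curvature by cocompactness, and Theorem \ref{thm:pseudo} applies.

The metrics $g_i(T)$ are $G_i$-invariant. They have uniform bounds on all derivatives of curvature and a uniform lower bound on the injectivity radius. By Lemma \ref{lem:holder}, the identity maps between the length spaces $(M_i,g_i)$ and $(M_i,g_i(T))$ are uniformly equicontinuous in both directions. Hence the new quotients have uniformly bounded diameter. Moreover, a subsequence of $(M_i,g_i(T),G_i,p_i)$ converges to a triple $(X',G',p')$, and the identity maps induce a homeomorphism $X\to X'$ that conjugates $G$ to $G'$.

Apply Theorem \ref{thm:smooth} to the metrics $g_i(T)$. Property \ref{c3} for the original metrics follows from Lemma \ref{lem:holder}. The other conclusions do not involve the metric.
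\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The group $\tilde G$ is closed, and $\tilde M/\tilde G=M/G$. We claim that for suitable constants, $\tilde G$ has a transitive $1$-completion $\hat G$. Otherwise there are counterexamples $(M_i,G_i)$ with $\diam(M_i/G_i)\to0$.

In case (a), this contradicts Theorem \ref{thm:B} with $Y$ a point. In case (b), a subsequence of $(\tilde M_i,\tilde G_i,\tilde p_i)$ converges to a non-collapsed limit with a transitive group of isometries. That limit has points all of whose tangent cones are $\R^n$ \cite{CC}, so every point has this property. This contradicts Theorem \ref{thm:C}, and the claim follows.

Since $\hat G$ acts properly and transitively, it preserves a homogeneous Riemannian metric on $\tilde M$. This metric is $\tilde G$-invariant, so it descends to a $G$-invariant locally homogeneous metric on $M$.

Write $\tilde M=\hat G_0/H$. The group $H$ is compact, and it is connected because $\tilde M$ is simply connected. By \ref{c2}, the group $N=\hat G_0/\tilde G_0$ is nilpotent. The image $\bar H$ of $H$ in $N$ is compact and connected, hence central. The map $\tilde M\to N/\bar H$ is a fiber bundle over a nilpotent Lie group, and its fibers are the $\tilde G_0$-orbits. The fibers are connected, so the base is simply connected.
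\end{proof}

\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
If the inequality fails, Theorem \ref{thm:A} applies. Since $\tilde M$ is compact, the simply connected nilpotent group over which it fibers is compact, hence trivial. So $\tilde G_0$ is transitive on $\tilde M$, and $G$ is transitive on $M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:perfect}]
Surjectivity of the bracket $\Lambda^2\g\to\g$ is an open condition on the structure constants. By Theorem \ref{thm:C}, $\hat\g_i$ is therefore perfect for large $i$. Its nilpotent quotient $\hat\g_i/\g_i$ is then trivial, so $\g_i=\hat\g_i$. By \ref{c1}, $G_i=\hat G_i$, and hence $M_i/G_i=M_i/\hat G_i$ is homeomorphic to $X/G$.
\end{proof}

\end{document}
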